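# The rectilinear crossing number is fixed-parameter tractable

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that one can decide in time $f(k)\cdot n$, for a computable function $f$, whether an $n$-vertex graph has a straight-line drawing with at most $k$ crossings. No polynomial-time algorithm was previously known for $k=4$, and it was open whether the problem is $\exists\mathbb R$-complete for some fixed $k$. The main step is a structure theorem: the existence of such a drawing is certified by a rooted minor whose size depends only on $k$.

## 1. Introduction

The *rectilinear crossing number* $\overline{\mathrm{cr}}(G)$ is the least number of crossing pairs of edges in a straight-line drawing of the simple graph $G$. The crossing number $\mathrm{cr}(G)$ allows curved edges.

**Previous results.** Grohe [11] showed that $\mathrm{cr}(G)\le k$ can be decided in time $f(k)n^2$. Linear-time algorithms are due to Kawarabayashi and Reed [14] and to Lokshtanov et al. [15]. Colin de Verdière and Hliněný [6] handle a wide range of variants that are invariant under homeomorphisms. Hamm, Klute and Parada [12] handle the pseudolinear crossing number, and describe geometric restrictions as a further goal.

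Much less is known for straight lines.

- Deciding $\overline{\mathrm{cr}}(G)\le k$ is $\exists\mathbb R$-complete when $k$ is part of the input (Bienstock [2]).
- Bienstock and Dean [3] showed that $\overline{\mathrm{cr}}(G)=\mathrm{cr}(G)$ when $\mathrm{cr}(G)\le 2$, and stated the same for $3$. This settles those values of $k$. They also gave graphs with $\mathrm{cr}=4$ and arbitrarily large $\overline{\mathrm{cr}}$.
- Schaefer, Cardinal and Miltzow [17, entry CG49] ask whether the problem remains $\exists\mathbb R$-complete for fixed $k$.

To my knowledge, no polynomial-time algorithm was known for any fixed $k\ge4$. Guessing the crossing pairs is not enough, because it leaves a system of polynomial inequalities in $2n$ real variables.

**Theorem 1.** There are a computable function $f$ and an algorithm that, given an $n$-vertex graph $G$ and an integer $k$, decides whether $\overline{\mathrm{cr}}(G)\le k$ in time $f(k)\cdot n$.

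The question in [17] therefore has a negative answer unless $\mathrm P=\exists\mathbb R$. The function $f$ obtained here is very large, and I do not try to optimize it.

**Method.** I follow the scheme of Fomin, Golovach, Sau, Stamoulis and Thilikos [8], which develops the irrelevant-vertex technique of Robertson and Seymour [16]. They split a solution into a *modulator*, whose effect has finitely many types, and a *target* property of the rest. In a large flat wall the modulator misses a buffer. The part enclosed by the buffer is exchanged for an equivalent part elsewhere in the wall, which makes the centre irrelevant. Courcelle's theorem then finishes the computation.

Their logic does not speak about coordinates, so their theorem does not apply directly. What is needed is a bounded combinatorial object that carries all the geometry and can play the role of the modulator. Theorem 2 below supplies it, and the target property becomes ordinary planarity.

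## 2. Skeletons and tools

A *constrained graph* is a simple graph with a set of distinguished three-vertex paths $axb$, called *bars*. The vertices of the bars are the *roots*. A *realization* is a crossing-free straight-line drawing in which $x$ lies on the segment $ab$ for every bar $axb$. Supergraphs inherit the bars.

A *$k$-planarization* of $G$ is obtained as follows. Choose at most $k$ pairs of non-adjacent edges, and order the pairs along each edge. For each pair, subdivide both edges and identify the two new vertices. At each new vertex, the two paths that follow the original edges are bars. There are at most $5k$ roots.

We have $\overline{\mathrm{cr}}(G)\le k$ if and only if some $k$-planarization has a realization. Indeed, a realization draws every subdivided edge as a segment. Conversely, a drawing can be perturbed so that no three edges cross at one point, and then planarized.

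A *triangulation* is a maximal planar simple graph with at least four vertices. A *rooted minor* is a minor that contains all roots, each root lying in its own branch set. A **skeleton** of a constrained graph $J$ is a triangulation that is a rooted minor of $J$, contains all bars, and has a realization.

**Theorem 2.** There is a computable function $N$ such that a constrained graph $H$ with at most $s$ roots has a realization if and only if some planar supergraph of $H$ has a skeleton with at most $N(s)$ vertices.

For a vertex set $X$, an *$X$-bridge* is an edge with both ends in $X$, or a component of $G-X$ together with its edges to $X$. Its vertices in $X$ are its *attachments*. Bridges of a cycle are defined in the same way, omitting the edges of the cycle.

A *nest of order $r\ge3$* consists of disjoint cycles $C_1,\dots,C_r$ and $r$ disjoint $C_1$–$C_r$ paths, called *rails*. Each rail meets the cycles in order and meets each of them in a path. In any embedding in the sphere, $C_i$ separates $C_{i-1}$ from $C_{i+1}$, since otherwise three rails would yield a planar $K_{3,3}$. So the cycles bound closed disks $\Delta_1\subset\dots\subset\Delta_r$.

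I use the following known results.

**(T1)** Triangulations are 3-connected and embed uniquely in the sphere, up to reflection. By Fáry's theorem, a triangulation has a straight-line drawing in which any chosen face is outer and is drawn as any chosen triangle. An inclusion-minimal vertex set that separates two connected vertex sets of a triangulation, and is disjoint from them, forms a cycle with those sets on opposite sides.

**(T2)** (Tutte.) A graph with a cycle $C$ is planar if and only if $C\cup B$ is planar for every $C$-bridge $B$ and the overlap graph of the bridges is bipartite. The overlap graph depends only on the attachment sets.

**(T3)** (Linkage combing [10].) There is a function $q$, with odd values, such that the following holds. Let a plane graph contain a nest of order $q(h)$ and at most $h$ disjoint paths whose ends lie outside the closed annulus between its first and last cycles. Then there are disjoint paths with the same pairs of ends that use only the rails in the closed annulus spanned by the three middle cycles. The function $q$ is computable, by the planar linkage bound of [1].

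**(T4)** (Golovach, Kolliopoulos, Stamoulis and Thilikos [9].) Consider a property of planar graphs with $t$ labelled terminals. Suppose that, whenever an embedded instance has a nest of order $\rho$ with no terminal in the interior of $\Delta_\rho$, deleting a vertex in the interior of $\Delta_1$ gives an equivalent instance. Then, in time $O_{t,\rho}(n)$, one can delete non-terminals to obtain an equivalent instance of treewidth $O_{t,\rho}(1)$.

## 3. Undoing contractions

The *quotient* of a graph by a partition into connected sets is the simple graph obtained by contracting each set.

**Lemma 3.** Let $Q$ be a 3-connected quotient of a triangulation $T$. Then $Q$ is obtained by successively contracting edges within parts, each lying in no separating triangle when it is contracted. All intermediate graphs, including $Q$, are triangulations.

*Proof.* In a triangulation with at least five vertices, contracting an edge that lies in no separating triangle gives a triangulation. So it suffices to find one such edge within a part, provided some part is not a singleton.

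Take an edge $uv$ within a part, and suppose it lies in a separating triangle $uvw$. This triangle meets at most two parts. Since $Q$ is 3-connected, all other parts lie on one side of it. Let $X$ be the set of vertices strictly on the other side. Every vertex of $X$ belongs to a part that meets the triangle, so it has a neighbour in its own part.

Choose a separating triangle with an inclusion-minimal side $X'\subseteq X$. Take $x\in X'$ and a neighbour $y$ of $x$ in the same part. A separating triangle containing $xy$ would have a side properly contained in $X'$. So $xy$ is the required edge. ∎

The next lemma proves the "if" direction of Theorem 2. It uses the vertex splitting familiar from proofs of Fáry's theorem.

**Lemma 4.** A planar constrained graph that has a skeleton has a realization.

*Proof.* Extend the graph to a triangulation $T$, and extend the branch sets of the skeleton $K$ to a partition of $V(T)$ into connected sets. The quotient is planar and has $K$ as a spanning subgraph, so it equals $K$. Starting from a realization of $K$, we undo the contractions of Lemma 3 without moving any root.

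Suppose $uv$ was contracted to a vertex now drawn at the origin. Let $a,b$ be the two common neighbours of $u$ and $v$. The rays towards $a$ and $b$ bound two sectors. By uniqueness of the embedding, one sector contains the remaining neighbours of $u$ and the other contains those of $v$. By symmetry, assume that the closed sector $\Sigma$ belonging to $u$ has angle at most $\pi$. Fix a vector $d$ in its interior. Either vertex can be kept at the origin:

- Put $v=0$ and $u=\varepsilon d$. The edges at $u$ lie in the interior of $\Sigma$, except possibly for their other ends. The remaining edges at $v$ avoid that interior.
- Put $u=0$ and $v=-\varepsilon d$. The remaining edges at $u$ lie in $\Sigma$. An edge $vy$ avoids $\Sigma$ except possibly at $y$. Indeed, if $(1-t)v+ty\in\Sigma$ with $0\le t<1$, then $ty$ lies in the interior of $\Sigma$, which is false.

In both cases no edge at $u$ crosses an edge at $v$. For small $\varepsilon$ no other intersection appears, because in the old drawing disjoint edges are at positive distance and adjacent edges have distinct directions.

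At most one of $u,v$ contains a root, and we keep that one at the origin. All bars therefore stay straight. ∎

## 4. Small skeletons exist

We need a standard rerouting fact.

**Lemma 5.** Let $Y_0,\dots,Y_m$ be disjoint nested cycles of a plane graph. Let $\ell$ disjoint paths join $Y_0$ to $Y_m$, with their interiors in the open annulus between these two cycles. Then $Y_1,\dots,Y_{m-1}$ and the paths can be rechosen within that annulus so that every path meets every cycle in a path.

*Proof.* Choose them so that their union has as few edges as possible. A *link* is a subpath of one of the paths whose ends lie on the cycles and which otherwise avoids the cycles.

No link has both ends on one cycle $Y_i$. Otherwise we could replace an arc of $Y_i$ by the link. That arc has an edge on none of the paths, so the union would shrink. Hence every link joins consecutive cycles.

If some path does not visit the cycles monotonically, it has a *peak*: it goes from $Y_{i-1}$ to $Y_i$, possibly follows $Y_i$, and returns to $Y_{i-1}$. Take a peak with $i$ minimum. Together with an arc $\alpha$ of $Y_{i-1}$, it bounds a disk between the two cycles. No link enters this disk, since such a link would have to end on the peak. So a path meeting the interior of $\alpha$ would have a lower peak. Thus the interior of $\alpha$ is unused, and replacing the peak by $\alpha$ shrinks the union. ∎

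*Proof of Theorem 2, "only if".* Enclose a realization of $H$ in a large triangle and extend it to a straight-line triangulation $T$. Then $T$ is its own skeleton. Let $K$ be a skeleton of $T$ with the fewest vertices, and fix a realization of $K$. We may assume $|V(K)|\ge5$. Let $S$ consist of the roots and the three outer vertices, and put $\sigma=s+3$.

**Step 1: degrees are bounded.** This step uses an argument of Cairns [5]. Suppose $v\notin S$ has degree at most five. Delete $v$ and triangulate the polygon formed by its neighbours. Every triangulation of a polygon with at most five vertices is a fan from some vertex $u$. We have therefore realized $K/uv$, which is a smaller skeleton.

So every vertex outside $S$ has degree at least six. Since $\sum_v(\deg v-6)=-12$ and all degrees are at least three, every degree is at most $3\sigma$. Consequently at most $L(p)=(3\sigma)^{p+2}$ vertices lie within distance $p+1$ of $S$.

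Define
$$p_0=0,\qquad p_{i+1}=p_i+1+L(p_i)^2.$$
We show that every vertex is within distance $p_\sigma$ of $S$, so that $N(s)=L(p_\sigma)$ works. Suppose a vertex $z$ is farther away. We will construct a smaller skeleton.

**Step 2: clusters.** For $j\le p_\sigma$, consider the subgraph induced by the vertices at distance more than $j$ from $S$, and let $U_j$ be its component containing $z$. A vertex outside $U_j$ with a neighbour in $U_j$ is within distance $j$ of $S$. Hence every component of $K-U_j$ meets $S$. Each such component also has a connected complement, since all the components are adjacent to $U_j$.

These components partition $S$, and the partition gets coarser as $j$ grows. So for some $i<\sigma$ it is constant on the interval from $p=p_i$ to $p'=p_{i+1}$. Put $L=L(p)$.

Call the components of $K-U_p$ *clusters*. Every bar lies in one cluster. For a cluster $A$ and $p\le j\le p'$, let $A_j$ be the vertex set of the component of $K-U_j$ containing $A$. The sets $A_{p'}$ of distinct clusters are disjoint.

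Let $\partial A_j$ be the set of vertices outside $A_j$ with a neighbour in $A_j$. These vertices have distance exactly $j+1$ from $S$. Thus
$$\partial A_j\subseteq A_{j+1}\setminus A_j\quad(p\le j<p'),\qquad |\partial A_p|\le L.$$

**Step 3: a cylindrical grid around each cluster.** Fix a cluster $A$. For $p<j\le p'$, let $\lambda_j$ be the least size of a subset of $A_j\setminus A$ that separates $A$ from $K-A_j$. These numbers are nonincreasing and lie between $3$ and $L$. Since $p'=p+1+L^2$, there is a $j$ with $p<j\le p'-L$ and $\lambda_j=\lambda_{j+L}$. Call this common value $\ell$.

By (T1), a separator attaining $\lambda_j$ is a cycle $Z$ of length $\ell$. It avoids $S$. Let $\Omega$ be its closed side containing $A$.

By Menger's theorem there are $\ell$ internally disjoint paths from $A$ to $K-A_{j+L}$. Each contains exactly one vertex of $Z$. For $j\le i<j+\ell$, the set $\partial A_i$ contains a cycle separating $A_i$ from $K-A_{i+1}$, again by (T1). This gives disjoint nested cycles $Z=Y_0,Y_1,\dots,Y_\ell$.

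Apply Lemma 5 to the portions of the paths from $Z$ to $Y_\ell$. We obtain a cylindrical grid minor with rows $0,\dots,\ell$ and one column starting at each vertex of $Z$. The closed disk bounded by $Y_\ell$ that contains $A$ has all its vertices in $A_{p'}$. So these disks are disjoint for distinct clusters.

**Step 4: closing each cluster off with a triangle.** Perturb the non-root vertices so that no cycle $Z$ has three collinear vertices. For each cluster $A$ we construct a realized triangulation $K_A$ that contains the part of $K$ in $\Omega$ and has a distinguished face $t_A$.

*The outer cluster.* One cluster $A^0$ contains the three outer vertices. For it, $\Omega$ is the unbounded side of the polygon $Z$. Erase the inside of $Z$ and triangulate the polygon. This amounts to clipping $\ell-3$ ears in succession, where clipping removes a vertex from the current cycle and joins its two neighbours. Let $t_{A^0}$ be the remaining triangle.

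*Every other cluster.* Here $\Omega$ is the bounded side of $Z$. Erase everything outside it. Triangulate the pockets between $Z$ and its convex hull $P$. A triangulated pocket has an ear whose tip is not an end of its hull edge. So this is again a sequence of at most $\ell-3$ ear clippings, ending at the boundary of $P$.

Choose an edge $ab$ of $P$. Choose a point $o$ just beyond $ab$ and strictly on the inner side of all other edge lines of $P$. Identify the plane with $x_3=1$ in $\mathbb R^3$, and take a linear form $g$ that is positive on $P$ and negative at $o$. The map $x\mapsto x/g(x)$ preserves segments in $P$. Since $g(o)<0$, it sends $o$ to a point $o'$ on the inner side of the image of $ab$ and beyond the images of all other edges. Apply this map and join $o'$ to all hull vertices. This gives $K_A$, with outer face $t_A=abo'$.

*The graph $K_A$ is a minor.* Let $y_1,\dots,y_d$ be the clipped vertices, in order. Vertices in the interior of $\Omega$ are singleton branch sets. The other branch sets come from the grid:

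- The vertex $y_i$ receives its column through row $i-1$.
- Each vertex of $t_A\cap Z$ receives its column through row $\ell-1$.
- If $o'$ is present, each hull vertex other than $a,b$ receives its column through row $d$. The vertex $o'$ receives the interior of the arc of row $d+1$ from column $a$ to column $b$ that crosses those columns. It then continues along one of those columns through row $\ell-1$.
- Suppose clipping $y_i$ creates the edge $y'y''$. Take the arc of row $i$ from column $y'$ to column $y''$ through column $y_i$. Its interior meets only columns among $y_1,\dots,y_i$, so it is unused. Add this interior to the branch set of $y'$.

This is a model of $K_A$. Distribute the rest of $Y_{\ell-1}$ among the three branch sets of $t_A$. Then extend the branch sets to cover the closed disk bounded by $Y_{\ell-1}$.

**Step 5: a 3-connected quotient.** Contract all these branch sets, for all clusters, to obtain a quotient $Q$ of $K$ with fewer vertices. Call the vertices of the graphs $K_A$ *special*. Then:

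1. The graphs $K_A$ are disjoint subgraphs of $Q$, and within $K_A$ only the vertices of $t_A$ have neighbours outside $K_A$.
2. No set $X$ of at most two vertices separates two special vertices.

Property 1 holds by construction. For property 2, if $X$ contains no special vertex, then $Q-X$ is a quotient of the connected graph $K-X$.

Otherwise, let $W$ be the subgraph of $K$ outside the open disks bounded by the cycles $Y_\ell$. It is 2-connected, because a path of $K$ avoiding a given vertex can be rerouted along those cycles. It is a subgraph of $Q$ with no special vertex, so $W-X$ is connected. Each $K_A-X$ is connected as well. Three disjoint column segments join $t_A$ to $W$, and one of them avoids $X$. This proves property 2.

While $Q$ has a separator $X$ of size at most two, take a component of $Q-X$ with no special vertex and contract it into an adjacent vertex of $X$. This deletes the component and, if it had two attachments, joins them by an edge. Both properties are preserved. We end with a 3-connected quotient $K'$ of $K$, which is a triangulation by Lemma 3.

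**Step 6: realizing $K'$.** By property 1 and 3-connectivity, every component of $K'-V(K_A)$ is adjacent to all three vertices of $t_A$. It therefore lies in the face $t_A$ of $K_A$.

Delete $V(K_A)\setminus t_A$ for every cluster $A$. What remains is a triangulation, or a single triangle, in which every $t_A$ is a face. By (T1), draw it with outer face $t_{A^0}$, inside the triangle $t_{A^0}$ of our drawing of $K_{A^0}$. Then insert an affine copy of every other $K_A$ into the face $t_A$.

Each bar lies in one cluster, and all maps used preserve segments. So this is a realization of $K'$. Thus $K'$ is a smaller skeleton of $T$, a contradiction. ∎

## 5. Moving a skeleton out of a nest

The next lemma is the buffer-and-exchange step. Statements of this kind are well known in graph minor theory.

**Lemma 6.** There is a computable function $r(h)\ge3$ such that the following holds. Let a plane graph $J$ have a nest of order $r=r(h)$ with no root in $\Delta_r$. If a triangulation $K$ with at most $h$ vertices is a rooted minor of $J$, then it has a model that avoids $\Delta_1$.

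*Proof.* Choose one edge of $J$ for each edge of $K$. In each branch set, choose a minimal tree connecting the ends of these edges and the root, if there is one. Their union $M$ is a subdivision of a graph $M_0$ of size $O(h)$ that has $K$ as a rooted minor. Let $h'=O(h)$ bound the number of branch vertices of $M$ and their neighbours in $M$, and put $q=q(h')$.

Consider a graph with at most $h'+q$ vertices, drawn in a disk with some terminals on the boundary. It can be drawn in a rectangle with the terminals on the top side. It is therefore a minor of a $g\times g$ grid, with the terminals rooted in order on the top row. There are finitely many such graphs, so one computable $g$ works for all of them.

Take $r$ large enough to provide $(q+1)g$ rails and $h'+1$ disjoint bands of $q$ consecutive cycles beyond $C_{g+1}$. The annulus of some band contains no branch vertex of $M$ and no neighbour of one in $M$. This band is the buffer.

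Number the rails cyclically. Apply (T3) to the buffer, with rails $g,2g,\dots,qg$, and to the nontrivial paths left when the branch vertices are deleted from $M$. Do this in the graph obtained from $J$ by deleting the other vertices of $M$. We get a new subdivision of $M_0$, with the same branch vertices, that meets the middle cycle $C_m$ of the buffer only by crossing it along some of these $q$ rails.

The part of this subdivision in $\Delta_m$ contains no root. It is a subdivision of a graph in a disk with at most $h'+q$ vertices, whose terminals are the places where it crosses $C_m$. The selected rails are $g$ apart, so $C_2,\dots,C_m$ and the full set of rails contain a $g\times g$ grid minor with the terminals in the required top-row positions. Exchange the part in $\Delta_m$ for its model in this grid. The result is a rooted model of $M_0$, and hence of $K$, that avoids $\Delta_1$. ∎

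From now on, put $r=r(N(5k))$ and $\rho=(4k+1)(r+1)$.

**Lemma 7 (irrelevant vertex).** Let $F\subseteq E(G)$. Suppose $G-F$ is embedded in the sphere and has a nest of order $\rho$, with no end of an edge of $F$ in $\Delta_\rho$. Let $v$ be a vertex in the interior of $\Delta_1$. If $\overline{\mathrm{cr}}(G-v)\le k$, then $\overline{\mathrm{cr}}(G)=\overline{\mathrm{cr}}(G-v)$.

*Proof.* The rectilinear crossing number is additive over components, and a component lying inside $\Delta_1$ is planar. So we may assume that $G$ is connected.

Take an optimal straight-line drawing of $G-v$. Its crossed edges have at most $4k$ ends. Hence, for some $i$, none of these ends lies in the closed annulus between $C_i$ and $C_{i+r}$ in the embedding of $G-F$.

Put $C=C_i$, and let $B$ be the $C$-bridge of $G$ containing $C_{i+1}$. Since $G$ is connected, every vertex outside $\Delta_{i+r}$ has a path to $C_{i+r}$ that avoids the earlier cycles. Thus $B$ contains all such vertices and all of $F$. It does not contain $v$.

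Restrict the drawing to $C\cup B$, and let $H$ be its planarization. By Theorem 2, some planar supergraph $T$ of $H$ has a skeleton $K$ with at most $N(5k)$ vertices.

Every root of $H$ is joined to $C_{i+r}$ by a path avoiding $C_i,\dots,C_{i+r-1}$. So Lemma 6 applies to the nest formed by these $r$ cycles in an embedding of $T$. It gives a connected model $M$ of $K$ that avoids $C$. If there are no roots, take $M$ to be empty instead.

The planar graph $H\cup M$ consists of $C$ and a single bridge with the same attachments as $B$. Add the other $C$-bridges of $G$. These are also bridges in the planar graph $G-F$, and $B$ has the same attachments as the bridge of $G-F$ containing $C_{i+1}$. By (T2), the resulting graph is planar.

It has a realization by Lemma 4, or by Fáry's theorem if there are no roots. This realization contains a straight-line drawing of $G$ whose crossing pairs all crossed in the original drawing of $G-v$. ∎

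Theorem 2 quantifies over arbitrary supergraphs. Lemma 6 lets us use one explicit supergraph instead.

A *dart* is a pair $(v,e)$ with $v$ an end of the edge $e$. Write $\bar\delta$ for the other dart of the same edge. A drawing defines a permutation $\pi$ that sends each dart to the next dart around its vertex.

Given $H$ and $\pi$, define $H^\pi$ as follows. For each dart $\delta=(v,e)$:

- add an $r\times r$ grid with vertices $(\delta,i,j)$;
- join $v$ to $(\delta,1,1)$;
- join $(\delta,i,r)$ to $(\pi(\bar\delta),i,1)$ for every $i$.

**Lemma 8.** Let $H$ be a connected constrained graph with at least one edge and at most $5k$ roots. If $\pi$ comes from a realization of $H$, then $H^\pi$ is planar and has a skeleton with at most $N(5k)$ vertices.

*Proof.* The orbits of $\delta\mapsto\pi(\bar\delta)$ are the face boundaries. So $H^\pi$ is obtained by lining each face with $r$ concentric rings, using one grid for each angle. It is planar.

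Extend the realization to a straight-line triangulation $T$. By Section 4, $T$ has a skeleton $K$ with at most $N(5k)$ vertices. Insert the rings. Redirect each edge of $T$ that enters the angle belonging to $\delta$ so that it ends at $(\delta,r,1)$. This gives a plane supergraph $T'$ of $H^\pi$. Contracting each grid into its vertex shows that $T$, and hence $K$, is a rooted minor of $T'$.

The rings of each face form a nest whose disks contain no root. Everything in $T'$ outside $H^\pi$ lies in the innermost disks of these nests. Apply Lemma 6 to each face in turn, each time deleting the vertices of its innermost disk. The remaining subgraph of $H^\pi$ has $K$ as a rooted minor. ∎

## 6. Removing parallel pieces

**Lemma 9.** Let $G$ be connected, and let $F$ be a given nonempty set of at most $k$ edges such that $G-F$ is planar. In time $O_k(n)$ one can find a connected subgraph $G'$ such that

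1. $\min(\overline{\mathrm{cr}}(G'),k+1)=\min(\overline{\mathrm{cr}}(G),k+1)$, and
2. deleting at most two vertices from $G'$ leaves at most $5k+2$ components.

*Proof.* Call a bridge *clean* if it has no edge of $F$. Deleting a bridge means deleting its edges and its vertices other than attachments. We use two rules.

**Rule 1.** Delete a clean $\{u\}$-bridge.

Such a bridge is planar. By (T1), it can be added to any drawing of the rest, inside a small empty triangle with a corner at $u$.

**Rule 2.** Consider the clean $\{u,v\}$-bridges attached to both $u$ and $v$. The *length* of such a bridge is the distance from $u$ to $v$ within it. Delete one of them, $B$, if there are $2k+1$ others that are no longer than $B$.

To justify this, take a straight-line drawing of the rest with at most $k$ crossings. One of those $2k+1$ bridges, $B'$, has no crossed edge. Let $Q=u\,q_1\dots q_{d-1}\,v$ be a shortest $u$–$v$ path in $B'$. Erase all of $B'$ except $Q$, and planarize. By Theorem 2, some planar supergraph $T$ of the result has a skeleton. No $q_i$ is a root.

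Slit an embedding of $T$ along $Q$. This opens a disk whose two sides are copies of $Q$. Both $B+uv$ and $B'+uv$ are planar, since they are minors of $G-F$. So $B\cup B'$ can be drawn in this disk, meeting its boundary only at $u$ and $v$.

Measure distances from $u$ in $B\cup B'$. The vertex $v$ has distance $d$. For $1\le i<d$, let $O_i$ be a thin open neighbourhood of the vertices at distance less than $i$ and of the open edges incident with them. Choose these sets so that the closure of $O_i$ lies in $O_{i+1}$, and the frontier of $O_i$ meets $B\cup B'$ only in vertices at distance $i$.

This frontier separates $u$ from $v$, so it contains an arc joining the two sides of the disk. The arcs are disjoint and occur in order. Place the two copies of $q_i$ at the ends of the $i$-th arc, and turn the arc into a path by adding edges along it.

The resulting planar graph contains a planarization of $G$ with no new crossing pairs. Contracting the added paths shows that it has $T$ as a rooted minor. By Lemma 4 it has a realization. Thus both rules preserve $\min(\overline{\mathrm{cr}},k+1)$.

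**Implementation.** Apply Rule 1 exhaustively using the block tree. Each vertex then has at most $k$ bridges.

Compute and root the SPQR tree of each 2-connected block [13]. If three or more bridges are attached to both $u$ and $v$, then $u,v$ are the poles of a P-node, and these bridges correspond to its children and its parent. A child bridge is clean exactly when, within the block, it contains no edge of $F$ and no cut vertex of $G$ other than its poles.

Compute cleanliness and pole distances bottom-up. This takes one shortest-path computation with positive integer weights at each node, which is linear time in total [18]. At each P-node, delete all but the $2k+1$ shortest clean children. These deletions are instances of Rule 2. They change no pole distance and create no new cut vertex or P-node.

Each pair now has at most $(2k+1)+k+1$ bridges attached to both vertices, and at most $2k$ attached to only one. ∎

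## 7. Bounded treewidth

**Lemma 10.** Let $G$ be connected and of treewidth at most $w$. Suppose that deleting at most two vertices leaves at most $c$ components. Then $\overline{\mathrm{cr}}(G)\le k$ can be decided in time $O_{k,w,c}(n)$, with a computable constant.

*Proof.* Compute a tree decomposition in linear time. From it, build a tree $\tau$ of maximum degree three such that

- the leaves of $\tau$ are the darts of $G$;
- the two darts of each edge have a common neighbour;
- for each edge of $\tau$, at most $w+1$ vertices have darts on both sides.

Consider the relational structure consisting of $G$, the incidence graph of $\tau$, and the incidences of darts with vertices and edges. It has treewidth $O(w)$. We express the problem in monadic second-order logic (MSO) on this structure.

*Rotations have bounded congestion.* Take a straight-line drawing with at most $k$ crossings, and let $\pi$ be its rotation. For each dart $\delta$, consider the path in $\tau$ from $\delta$ to $\pi(\delta)$. We claim that each edge of $\tau$ lies on at most $\beta=\beta(k,w,c)$ of these paths.

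An edge at a leaf lies on at most two. Any other edge of $\tau$ partitions $E(G)$ into two classes. Let $X$ consist of the vertices incident with both classes and the ends of all crossed edges. Then $|X|\le x=w+1+4k$, and each $X$-bridge lies within one class.

There are at most $b=(c+1)x^2+2x^3$ bridges. At most $x^2$ are edges with both ends in $X$. The others are uncrossed. At most $cx^2$ of them have one or two attachments. At most two are attached to any given triple, since three would give a planar $K_{3,3}$ minor.

The path from $\delta$ to $\pi(\delta)$ uses our tree edge only if these darts lie in different bridges at a vertex $v\in X$. No ordered pair of distinct bridges occurs in this way twice at $v$. Otherwise the two bridges would alternate around $v$, giving two uncrossed cycles that meet only at $v$ and cross there. So $\beta=xb^2$ works.

*Rotations can be guessed in MSO.* Each node of $\tau$ lies on at most $3\beta$ paths. Root $\tau$ and colour the paths greedily, in order of the depth of their highest nodes. This uses at most $3\beta$ colours and makes paths of equal colour disjoint. This is the guidance-system device of [4].

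For each colour, record the set of tree edges used, the set of starting darts, and the set of ending darts. Then $\pi(\delta)=\delta'$ holds exactly when, for some colour, $\delta$ is a starting dart, $\delta'$ is an ending dart, and they are connected by edges of that colour. Thus $9\beta$ sets define $\pi$ by a fixed MSO formula.

*The sentence.* For each configuration of bars on at most $5k$ labelled roots, list the triangulations with at most $N(5k)$ vertices that contain the bars and have a realization. These finite lists are computable, because the first-order theory of the reals is decidable.

The sentence asserts that there exist

- edges specifying a $k$-planarization $H$, and rotations at its new vertices, and
- $9\beta$ sets defining $\pi$ at the original vertices,

such that $H^\pi$ is planar and has a graph from the appropriate list as a rooted minor.

The finitely many crossing orders and rotations at new vertices are handled by a disjunction. The graph $H^\pi$ is obtained by an MSO transduction that makes $r^2$ copies of each dart and adds boundedly many further vertices. Planarity and containment of a fixed rooted minor are MSO-definable. So the assertion is an effectively constructible MSO sentence [7].

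If $\overline{\mathrm{cr}}(G)\le k$, the sentence holds by Lemma 8. Conversely, whatever relation the sets define, $H^\pi$ is a supergraph of $H$. So if the sentence holds, Lemma 4 gives a realization of $H$. Courcelle's theorem [7] evaluates the sentence in linear time. ∎

## 8. Proof of Theorem 1

1. Reject if $G$ has more than $3n+k$ edges. Otherwise find a topological drawing with at most $k$ crossings in time $O_k(n)$ [14, 15]. If there is none, reject, since $\mathrm{cr}\le\overline{\mathrm{cr}}$.
2. Let $F$ contain one edge from each crossing, so that $G-F$ is planar. If $F$ is empty, accept by Fáry's theorem.
3. Take the ends of the edges of $F$ as terminals of $G-F$. Consider the property that adding $F$ gives a graph of rectilinear crossing number at most $k$. By Lemma 7, it satisfies the hypothesis of (T4) with nests of order $\rho+1$. Apply (T4) and restore $F$. This gives an equivalent instance whose treewidth is bounded in terms of $k$.
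4. Discard the components that contain no edge of $F$, as they are planar. Apply Lemma 9 to each of the at most $k$ remaining components.
5. For each resulting graph, compute $\min(\overline{\mathrm{cr}},k+1)$ by applying Lemma 10 with the bounds $0,\dots,k$. Accept if and only if these values sum to at most $k$.

Correctness follows from the cited lemmas and from the additivity of $\overline{\mathrm{cr}}$ over components. Each step takes time linear in $n$, with a computable dependence on $k$. ∎

Tool (T4) is needed only for linear time. Finding nests with the excluded-grid theorem and applying Lemma 7 one vertex at a time gives running time $f(k)\cdot n^2$.
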